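# Sharp obstructions to actions of mapping class groups and Aut(Fₙ) on products of quasi-trees and hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which mapping class groups, braid groups, and groups $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ act properly on a finite product of locally finite quasi-trees. The same classification holds for finite-dimensional CAT(0) cube complexes. In particular, the braid group $B_n$ is not virtually special for $n\ge4$. For purely loxodromic actions on products of locally finite hyperbolic graphs, we find the exact range for closed surfaces and for $\mathrm{Aut}(F_n)$. We also answer two questions of Button.

## 1. Introduction

Actions are by isometries, and actions on cube complexes are by automorphisms. Hyperbolic spaces and quasi-trees are geodesic. A proper action means a metrically proper one. An isometry $g$ is *loxodromic* if $\tau(g)=\lim d(x,g^nx)/n>0$. An action is *purely loxodromic* if every element of infinite order is loxodromic. Write $S_{g,p}$ for the orientable surface of genus $g$ with $p$ punctures.

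### Previous results

Let $\mathcal M$ be the class of groups acting properly and purely loxodromically on a finite $\ell^2$-product of locally finite hyperbolic graphs. Button [B1] proved that the following groups are not in $\mathcal M$, and do not act properly on a finite product of locally finite quasi-trees:

- mapping class groups in genus at least 3, and in genus 2 with boundary or at least two punctures;
- $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for $n\ge4$.

Without local finiteness, mapping class groups do act properly on finite products of quasi-trees [BBF]. Button asked two questions.

1. For $n\ge4$, does $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ act on a finite product of quasi-trees with quasi-isometrically embedded orbits?
2. In genus at least 3, can a finite-index subgroup of the mapping class group act on a proper hyperbolic space with a power of a Dehn twist loxodromic?

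He later related actions on locally finite quasi-trees to actions on trees [B2].

For finite-dimensional CAT(0) cube complexes, proper actions of the groups above and of $\mathrm{Aut}(F_3)$ are excluded by [Ge, KL, BH, Br]. For $B_n$ with $n\ge4$, proper *cocompact* actions are excluded, even virtually [HJP, Ha]. Wise asked whether braid groups are virtually special [Wi, Problem 13.4]. Wu and Ye [WY] record this as open in August 2026, and prove that pure braid groups are RFRS.

### New results

**Theorem A.** Let $G$ be one of
$$\mathrm{Mod}(S_{g,p})\ (3g-3+p\ge2),\quad B_n\ (n\ge4),\quad \mathrm{Aut}(F_n)\ (n\ge2),\quad \mathrm{Out}(F_n)\ (n\ge3), \tag{1}$$
or, more generally, any group containing the pure mapping class group $\mathrm{PMod}(S_{0,5})$. Suppose a finite-index subgroup $G_0\le G$ acts on spaces $Y_1,\dots,Y_m$, each of which is a proper quasi-tree or a finite-dimensional CAT(0) cube complex. Then some free subgroup of rank two in $G_0$ has bounded orbits on every $Y_i$.

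The cube complexes need not be locally finite. All four ranges in (1) are sharp.

**Corollary B.** For $G=\mathrm{Mod}(S_{g,p})$, $B_n$, $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$, the following are equivalent.

- (a) $G$ acts properly on a finite product of locally finite quasi-trees.
- (b) $G$ acts properly on a finite-dimensional CAT(0) cube complex.
- (c) A finite-index subgroup of $G$ embeds in a right-angled Artin group.
- (d) $G$ is not in the list (1).

Thus Button's quasi-tree theorem extends to $S_{2,0}$, $S_{2,1}$, $S_{1,p}$ $(p\ge2)$, $S_{0,p}$ $(p\ge5)$, $B_n$ $(n\ge4)$, $\mathrm{Aut}(F_2)$, $\mathrm{Aut}(F_3)$ and $\mathrm{Out}(F_3)$. Since special groups embed in right-angled Artin groups, Wise's problem has a negative answer.

For general hyperbolic factors we prove the following.

**Theorem C.**

1. Let $c$ be a curve on $S=S_{g,p}$ with a complementary component of genus at least 2. (Every curve qualifies if $g\ge3$.) No power of the twist $T_c$ is loxodromic in any action of a finite-index subgroup of $\mathrm{Mod}(S)$ on a proper hyperbolic space or a Euclidean space.
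2. Let $G$ be $\mathrm{Aut}(F_n)$ with $n\ge3$, or $\mathrm{Out}(F_n)$ with $n\ge4$. Then $G$ has an element of infinite order no power of which is loxodromic in any action of a finite-index subgroup on a hyperbolic space, proper or not, or on a Euclidean space.
3. Every braid group acts freely by isometries on a finite-dimensional Euclidean space.

Consequently $\mathrm{Mod}(S_{g,0})\in\mathcal M$ if and only if $g\le2$, and $\mathrm{Aut}(F_n)\in\mathcal M$ if and only if $n\le2$.

Parts 1 and 2 answer Button's Questions 2 and 1 negatively. They are short applications of the Busemann character [CCMT] and of Gersten's argument [Ge]. We do not decide membership in $\mathcal M$ for $\mathrm{Out}(F_3)$, $\mathrm{Mod}(S_{2,1})$, or $\mathrm{Mod}(S_{1,p})$ with $p\ge3$.

Part 3 shows that Theorem A cannot follow from the centraliser condition of [B1], which holds throughout $\mathcal M$. We deduce it from a structure theorem. Call a subgroup *locally elliptic* if its finitely generated subgroups have bounded orbits.

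**Theorem D.** Let $X$ be a smooth connected complex quasi-projective surface. Let $G=\pi_1(X)$ act on a finite-dimensional CAT(0) cube complex or on a proper quasi-tree. Then some finite-index subgroup of $G$ has a homomorphism to $\mathrm{PSL}_2(\mathbb R)^r$, for some $r$, with locally elliptic kernel.

For *compact* Kähler manifolds, factorisation theorems of this kind are due to Gromov–Schoen for trees [GS], and to Delzant–Py for *locally finite* cube complexes [DP]. We borrow the strategy of harmonic functions on covers, followed by a cup-product argument, from [DG, NR, DP]. We also use Li's observation that slow energy growth suffices for pluriharmonicity [Li].

There are two new ingredients. An averaging construction (Lemma 3.3) controls the energy when loops around the divisor at infinity act loxodromically. A multiplicity bound (Lemma 3.6) replaces local finiteness.

## 2. Quoted results

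**Products.** Given an isometric action on a finite $\ell^2$-product of graphs, group the factors that are lines into one Euclidean factor. Then a finite-index subgroup acts factorwise [B1, Corollary 4.3]. For countable groups, properness can be omitted from the definition of $\mathcal M$. The class $\mathcal M$ is closed under subgroups and finite-index supergroups [B1, Propositions 5.2, 5.3].

**(T1)** [CCMT, §3] If a group fixes a boundary point of a hyperbolic space, its Busemann quasimorphism $\beta$ satisfies $|\beta|=\tau$. It is a homomorphism to $\mathbb R$ if the group is abelian or the space is proper.

**(T2)** [B2, §5] A finitely generated group acting on a quasi-tree without loxodromic elements has bounded orbits.

**(T3)** [MSW, Theorem 1] A cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on such a tree. *Bushy* means that every point is uniformly close to a vertex with at least three unbounded complementary components.

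Let $Y$ be a finite-dimensional CAT(0) cube complex with visual boundary $\partial Y$. We regard a halfspace $h$ as a set of vertices, with complement $h^*$ and hyperplane $\hat h$. At most $\dim Y$ hyperplanes are pairwise transverse. The complex is *irreducible* if its hyperplanes cannot be partitioned into two nonempty mutually transverse families. An action is *essential* if no orbit lies in a bounded neighbourhood of a halfspace.

**(T4)** [CS, Propositions 2.6, 3.5] If $G$ has no finite orbit in $Y\cup\partial Y$, then it acts essentially on an invariant convex subcomplex, possibly after subdivision. This subcomplex is a finite product of irreducible complexes, on which a finite-index subgroup acts factorwise.

**(T5)** [CS, §1.2, Theorem E, Lemma 7.1] Suppose $Y$ is irreducible and $G$ acts essentially, with no finite orbit in $Y\cup\partial Y$. Then:

- (i) for every $h$ there is $g\in G$ with $h^*\subsetneq gh$;
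- (ii) whenever $k\subseteq h$ there is $g\in G$ with $gh\subsetneq k$;
- (iii) some two disjoint hyperplanes are *strongly separated*, meaning that no hyperplane is transverse to both;
- (iv) there are three pairwise disjoint halfspaces.

**(T6)** (Caprace, [CFI, Theorem B.1]) Suppose $G$ fixes a point of the Roller compactification of $Y$. Such a point is a choice of one side of each hyperplane, with any two chosen sides intersecting. Then $G$ has a locally elliptic normal subgroup with finitely generated virtually abelian quotient.

## 3. The irreducible case

**Proposition 3.** Let $G=\pi_1(X)$ be as in Theorem D, acting on $Y$ as in (T5). There is a homomorphism $\rho:G\to\mathrm{PSL}_2(\mathbb R)$ whose kernel has bounded orbits on $Y$.

The proof occupies this section. Constants $C$ may change from line to line, but do not depend on the parameters $\varepsilon$ and $R$ below.

### Set-up

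Write $X=\overline X\setminus D$, where $\overline X$ is smooth and projective and $D$ has simple normal crossings. Cover $\overline X$ by finitely many bidiscs $U_\alpha=\{|z_1|,|z_2|<1/e\}$, with coordinates defined near their closures. Choose them so that $D$ is given there by $z_1\cdots z_k=0$, where $k=k(\alpha)\in\{0,1,2\}$. For $j\le k$ write $z_j=\exp(-s_j+2\pi i\theta_j)$.

Give $X$ a complete Kähler metric of Poincaré type [CG]. On $U_\alpha\setminus D$ it is uniformly comparable to
$$\sum_{j\le k}\frac{ds_j^2+d\theta_j^2}{s_j^2}+\sum_{j>k}|dz_j|^2 .$$

Let $\sigma_i$ be sections defining the components of $D$, with Hermitian norms at most 1. Put
$$t=1-\sum_i\log\|\sigma_i\|,\qquad w=t^{-\varepsilon}\quad(0<\varepsilon\le\tfrac12).$$
On $U_\alpha$, the function $t\ge1$ differs from $\sum_{j\le k}s_j$ by a function smooth on $\overline{U_\alpha}$. Since $\int_1^\infty s^{-1-2\varepsilon}ds=1/(2\varepsilon)$, we have
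$$|dt|,\ |d\theta_j|\le Ct,\qquad |dw|\le C\varepsilon w,\qquad \int_X w^2t\le C/\varepsilon. \tag{2}$$

Let $\mathcal H$ be the set of halfspaces of $Y$. It is countable, since every hyperplane separates two points of a fixed orbit. For a vertex $y$, define $\mathbf 1_y:\mathcal H\to\{0,1\}$ to be 1 exactly on the halfspaces containing $y$. In $\ell^2(\mathcal H)$,
$$|\mathbf 1_y-\mathbf 1_{y'}|^2=2\,d(y,y'), \tag{3}$$
where $d$ is the combinatorial distance. Fix a vertex $o$. Then $G$ acts isometrically on the affine Hilbert space $\mathbf 1_o+\ell^2(\mathcal H)$. It preserves the closed convex hull $\mathcal C$ of the points $\mathbf 1_y$.

A family $v=(v_h)_{h\in\mathcal H}$ of functions on the universal cover $\widetilde X$ is *equivariant* if $v_{gh}(gx)=v_h(x)$. This is the same as a function on the possibly disconnected covering space
$$M=(\widetilde X\times\mathcal H)/G$$
of $X$. The functions $|v|^2=\sum_h v_h^2$ and $|dv|^2=\sum_h|dv_h|^2$ descend to $X$. Their integrals over $X$ are the squared $L^2$-norms on $M$, which we denote by $\|v\|^2$ and $\|dv\|^2$.

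### A Poincaré inequality

**Lemma 3.1** (compare [DP, §2.3]). There is a finite set $E\subset G$ such that $|\xi|\le C\sum_{g\in E}|g\xi-\xi|$ for all $\xi\in\ell^2(\mathcal H)$.

*Proof.* Otherwise there are almost invariant unit vectors. Their squares accumulate to an invariant mean on $\mathcal H$. This gives an invariant finitely additive probability measure $m$ on the set of hyperplanes.

By (T5)(ii) and (iii), there is a nested chain $(g^nk)_{n\in\mathbb Z}$ with pairwise strongly separated hyperplanes. Any hyperplane $\hat h$ meets at most one of these. It therefore lies between $g^{-N}\hat k$ and $g^N\hat k$ for some $N$. Hence its translates by powers of $g^{2N+1}$ are pairwise strongly separated. The set of hyperplanes equal or transverse to $\hat h$ thus has infinitely many disjoint translates, so it has measure zero.

Let $\mu(h)$ be the measure of the set of hyperplanes lying strictly on the $h$ side of $\hat h$. We have shown that $\mu(h)+\mu(h^*)=1$. By (T5)(i), $\mu(h^*)\le\mu(h)$ for every $h$. So $\mu\equiv\frac12$, which contradicts (T5)(iv). ∎

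**Lemma 3.2.** Every $v\in W^{1,2}(M)$ satisfies $\|v\|\le C\|dv\|$.

*Proof.* Hardy's inequality gives
$$\int_1^\infty\phi^2\,\frac{ds}{s^2}\le C\int_1^2\phi^2\,\frac{ds}{s^2}+C\int_1^\infty|s\phi'|^2\,\frac{ds}{s^2}.$$
Apply this to $\phi=|v|$ in each variable $s_j$ in turn, and sum over the charts. Since $|d|v||\le|dv|$, we obtain a compact set $K\subset X$, independent of $v$, with
$$\|v\|^2\le C\int_K|v|^2+C\|dv\|^2 .$$

Choose a relatively compact open set $B\subset\widetilde X$ whose image contains $K$. Choose a connected, relatively compact smooth domain $B'$ containing $B$ and all $gB$ with $g\in E$. Let $\xi\in\ell^2(\mathcal H)$ be the average of $v$ over $B'$. The map $B'\to X$ has bounded multiplicity, so the usual Poincaré inequality, applied coordinatewise, gives
$$\int_{B'}|v-\xi|^2\le C\|dv\|^2 .$$
For $x\in B$ and $g\in E$, equivariance gives $|g\xi-\xi|\le|\xi-v(x)|+|v(gx)-\xi|$. Integrating over $B$ and applying Lemma 3.1 yields $|\xi|\le C\|dv\|$. Hence $\int_K|v|^2\le C\|dv\|^2$. ∎

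### A map with slowly growing energy

**Lemma 3.3.** There is a smooth equivariant map $f:\widetilde X\to\mathcal C$ with $|df|^2\le Ct$.

*Proof.* Fix $\alpha$. Let $\widetilde U_\alpha$ be the universal cover of $U_\alpha\setminus D$. Its deck group $\mathbb Z^k$ translates $\theta=(\theta_1,\dots,\theta_k)$. Choose a lift $\iota_\alpha:\widetilde U_\alpha\to\widetilde X$. It is equivariant for a homomorphism $\mathbb Z^k\to G$, written $a\mapsto\gamma^a$. The preimage of $U_\alpha\setminus D$ in $\widetilde X$ is $G\times_{\mathbb Z^k}\widetilde U_\alpha$.

Let $b\ge0$ be a smooth function on $\mathbb R^k$, equal to 1 on $[-1,1]^k$ and supported in $[-2,2]^k$. Define functions on $\widetilde U_\alpha$ by
$$p_a=\frac{b((\theta-a)/t)}{\sum_{a'\in\mathbb Z^k}b((\theta-a')/t)}\qquad(a\in\mathbb Z^k).$$
The denominator is at least $t^k$ and has at most $Ct^k$ nonzero terms. By (2), each term has differential of norm at most $C$. Hence $\sum_ap_a=1$ and $\sum_a|dp_a|\le C$.

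For $x=g\iota_\alpha(y)$ put
$$f_\alpha(x)=\sum_a p_a(y)\,\mathbf 1_{g\gamma^ao}\in\mathcal C .$$
This is well defined because $p_a(a'y)=p_{a-a'}(y)$, and it is smooth and equivariant. We may choose the representation of $x$ so that $\theta(y)\in[0,1]^k$. Then only terms with $|a|\le Ct$ contribute. For these, (3) gives $|\mathbf 1_{g\gamma^ao}-\mathbf 1_{go}|\le C\sqrt t$. Since $\sum_a dp_a=0$, we get
$$|f_\alpha(x)-\mathbf 1_{go}|\le C\sqrt t,\qquad |df_\alpha|\le C\sqrt t. \tag{4}$$

Let $(\varphi_\alpha)$ be a smooth partition of unity on $\overline X$ subordinate to $(U_\alpha)$. Then $|d\varphi_\alpha|\le C$. We claim that
$$|f_\alpha-f_\beta|\le C\sqrt t\quad\text{over }\operatorname{supp}\varphi_\alpha\cap\operatorname{supp}\varphi_\beta. \tag{5}$$

Let $\widehat X$ be the real oriented blow-up of $\overline X$ along $D$, obtained locally by passing to polar coordinates in $z_1,\dots,z_k$. It is a compact manifold with corners whose interior is $X$, and $G$ acts properly discontinuously on its universal cover. Let $B_\alpha$ be the set of points $\iota_\alpha(y)$ with $y$ over $\operatorname{supp}\varphi_\alpha$ and $\theta(y)\in[0,1]^k$. This set is relatively compact in that cover. So if $x\in gB_\alpha\cap g'B_\beta$, then $g^{-1}g'$ belongs to a fixed finite set, and $|\mathbf 1_{go}-\mathbf 1_{g'o}|\le C$. Now (5) follows from (4).

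Set $f=\sum_\alpha\varphi_\alpha f_\alpha$. At a point where $\varphi_\beta>0$,
$$df=\sum_\alpha\varphi_\alpha\,df_\alpha+\sum_\alpha (f_\alpha-f_\beta)\,d\varphi_\alpha .$$
By (4) and (5), $|df|\le C\sqrt t$. ∎

### Harmonic functions

**Lemma 3.4.** There is an equivariant family of harmonic functions $u_h:\widetilde X\to[0,1]$ such that:

- (a) $u_h+u_{h^*}=1$;
- (b) if every vertex lies in at most $\nu$ members of $A\subset\mathcal H$, then $\sum_{h\in A}u_h\le\nu$;
- (c) $\|w\,du\|^2\le C/\varepsilon$ for all sufficiently small $\varepsilon$;
- (d) $u(x)\in\mathbf 1_o+\ell^2(\mathcal H)$ for almost every $x$;
- (e) no $u_h$ is constant.

*Proof.* Let $W_R\subset W^{1,2}(M)$ be the closed subspace of functions vanishing almost everywhere on $\{t>R\}$. By Lemma 3.2, $\|dv\|$ is an equivalent Hilbert norm on $W_R$. So there is a unique $v\in W_R$ minimising $\int_{\{t\le R\}}|df+dv|^2$. Put $u^R=f+v$. Then
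$$\int_M\langle du^R,d\psi\rangle=0\qquad(\psi\in W_R), \tag{6}$$
so $u^R$ is harmonic on $\{t<R\}$.

Nearest-point projection onto $\mathcal C$ is equivariant and 1-Lipschitz, and it fixes the values of $f$. Composing $u^R$ with it gives a competitor of no greater energy. By uniqueness, $u^R$ takes values in $\mathcal C$. Hence $0\le u_h^R\le1$, and $u^R$ satisfies (a) and (b), because these are closed convex conditions satisfied by every $\mathbf 1_y$.

Taking $\psi=w^2v$ in (6) and using (2) gives
$$\|w\,du^R\|^2\le\|w\,du^R\|\,\big(\|w\,df\|+C\varepsilon\|wv\|\big).$$
Lemma 3.2 applied to $wv$ gives
$$\|wv\|\le C\big(\|w\,du^R\|+\|w\,df\|+\varepsilon\|wv\|\big).$$
For $\varepsilon$ below a constant independent of $R$, these combine to give
$$\|w\,du^R\|+\|w(u^R-f)\|\le C\|w\,df\|\le C\varepsilon^{-1/2}. \tag{7}$$
The last inequality uses Lemma 3.3 and (2).

The functions $u_h^R$ are uniformly bounded and $\mathcal H$ is countable. So along some sequence $R\to\infty$, each $u^R_h$ converges smoothly on compact sets to a harmonic function $u_h$. Properties (a) and (b) pass to the limit. So does (7), by Fatou's lemma, and this gives (c) and (d).

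For (e), use (T5)(ii) to choose $g$ with $gh\subsetneq h$. For large $n$ we have $o\in g^{-n}h$ and $o\notin g^nh$. At a point $x$ as in (d), it follows that
$$u_h(g^nx)=u_{g^{-n}h}(x)\to1,\qquad u_h(g^{-n}x)=u_{g^nh}(x)\to0. \qquad ∎$$

**Lemma 3.5.** Let $M'$ be a covering space of $X$. Let $\eta$ be a smooth complex 1-form on $M'$ with $\int_{M'}w^2|\eta|^2\le C/\varepsilon$ for all small $\varepsilon$. Let $\Omega$ be a smooth closed 2-form with $d\eta\wedge\overline\Omega=\pm|\Omega|^2\,\mathrm{vol}$, for a fixed sign. Then $\Omega=0$.

*Proof.* We may assume $M'$ is connected. Norms in this proof are taken on $M'$. For a compactly supported Lipschitz function $\phi$, apply Stokes' theorem to $\phi^2\eta\wedge\overline\Omega$. The Cauchy–Schwarz inequality then gives
$$\|\phi\,\Omega\|\le C\,\big\||d\phi|\,\eta\big\| .$$
Since $M'$ is complete, there are compactly supported cut-off functions $\chi_j\uparrow1$ with $|d\chi_j|\le1/j$. Take $\phi=w\chi_j$ and let $j\to\infty$. By (2),
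$$\|w\,\Omega\|\le C\varepsilon\|w\eta\|\le C\sqrt\varepsilon .$$
As $\varepsilon\to0$ we have $w\uparrow1$, so $\Omega=0$. ∎

**Lemma 3.6.** Each $u_h$ is pluriharmonic, and $\partial u_h\wedge\partial u_k=0$ for all $h,k\in\mathcal H$.

*Proof.* On $M$ take $\eta=d^cu$ and $\Omega=dd^cu$. Since $u$ is harmonic, $\Omega$ is a primitive real $(1,1)$-form on a Kähler surface. Hence $\Omega\wedge\Omega=-|\Omega|^2\mathrm{vol}$. Lemmas 3.4(c) and 3.5 give $dd^cu=0$. So each $\partial u_h$ is a closed holomorphic 1-form.

Now suppose that $h\cap k=\emptyset$. Let $O$ be the $G$-orbit of the pair $(h,k)$. For a halfspace $k'$, put $A(k')=\{h':(h',k')\in O\}$.

We claim that each vertex lies in at most $\dim Y$ members of $A(k')$. Suppose two distinct members contain a common vertex. Their complements also intersect, since both contain $k'$. They are at the same distance from $k'$, so neither contains the other: a path from $k'$ would enter the larger one strictly earlier. Their hyperplanes are therefore transverse, which proves the claim.

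By Lemma 3.4(b) and the inequality $u_{h'}^2\le u_{h'}$,
$$\sum_{(h',k')\in O}u_{h'}^2\,|du_{k'}|^2\le(\dim Y)\,|du|^2. \tag{8}$$

On the cover $M'=\widetilde X/(\mathrm{Stab}(h)\cap\mathrm{Stab}(k))$, take
$$\eta=u_h\,\partial u_k,\qquad\Omega=\partial u_h\wedge\partial u_k .$$
The left side of (8) is the sum of $u_h^2|du_k|^2$ over a fibre of $M'\to X$. Hence $\int_{M'}w^2|\eta|^2\le C/\varepsilon$. The form $\Omega$ is closed. The difference $d\eta-\Omega$ has type $(1,1)$, so $d\eta\wedge\overline\Omega=\Omega\wedge\overline\Omega=|\Omega|^2\mathrm{vol}$. Lemma 3.5 gives $\Omega=0$.

By Lemma 3.4(a), it follows that $\partial u_h\wedge\partial u_k=0$ whenever $\hat h$ and $\hat k$ are not transverse. By Lemma 3.4(e), each $\partial u_h$ is nonzero on a dense open set, so this relation is transitive. Since $Y$ is irreducible, any two hyperplanes are joined by a finite sequence in which consecutive terms are not transverse. The lemma follows. ∎

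### Proof of Proposition 3

This step is a form of Stein factorisation. Choose holomorphic functions $F_h$ on $\widetilde X$ with real parts $u_h$. Put $\Phi=(F_h):\widetilde X\to\mathbb C^{\mathcal H}$. All the $F_h$ are nonconstant, and $dF_h\wedge dF_k=0$. For $g\in G$ we have $\Phi\circ g=A_g\circ\Phi$, where $A_g$ permutes the coordinates and adds imaginary constants. Fix one index $h_0$ and write $F=F_{h_0}$.

**Step 1: a Riemann surface of germs.** A *branch* is an injective map $\psi$ from a disc to $\mathbb C^{\mathcal H}$ whose coordinates are all holomorphic and nonconstant. Branches have the following property.

$(*)$ Let $\psi_1,\psi_2$ be branches defined near 0. Suppose $\psi_1(a_n)=\psi_2(b_n)$, where $a_n,b_n\to0$ and $a_n\ne0$. Then their germs at 0 differ by a biholomorphic reparametrisation.

To see this, reparametrise so that the $h_0$-coordinates are $c+\zeta^p$ and $c+\zeta^q$. Write $a_n=r_n^q$. Along a subsequence, $b_n=\lambda r_n^p$ for a fixed $q$th root of unity $\lambda$. The identity theorem gives $\psi_1(r^q)=\psi_2(\lambda r^p)$ for all small $r$. Injectivity of both branches forces $p=q$, which proves $(*)$.

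Let $\mathcal S$ be the set of pointed germs $[\psi,a]$ of branches, modulo biholomorphic reparametrisation. The injective maps $a\mapsto[\psi,a]$ form a holomorphic atlas on $\mathcal S$. By $(*)$, two germs without disjoint neighbourhoods are equal, so $\mathcal S$ is Hausdorff. Each $A_g$ induces a biholomorphism of $\mathcal S$.

**Step 2: a map to $\mathcal S$.** Let $Z\subset\widetilde X$ be the set of points having a coordinate bidisc on which $\Phi$ depends only on the first coordinate. This set is open and $G$-invariant.

Suppose the reduced curve $\{F=F(x)\}$ is smooth at $x$. Then $F=F(x)+z^m$ for some local coordinate $z$. So $dF_h\wedge dz=0$ for all $h$, and $x\in Z$. Near any point $x_0$, the critical points of $F$ lie on the curve $\{F=F(x_0)\}$, whose reduced structure has isolated singularities. Hence $\widetilde X\setminus Z$ is closed and discrete. As $\widetilde X$ has real dimension four, $Z$ is connected and simply connected.

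Near $x\in Z$ write $\Phi=\phi(z)$, with $z$ chosen so that $F=F(x)+z^m$. The $m$th roots of unity $\lambda$ satisfying $\phi(\lambda z)\equiv\phi(z)$ form a group, of order $e$ say. Then $\phi(z)=\psi(z^e)$ for some $\psi$ with holomorphic coordinates.

The map $\psi$ is injective near 0. Indeed, $\phi(z')=\phi(z)$ implies $z'=\lambda z$ with $\lambda^m=1$. If $\lambda$ is outside the group, some coordinate of $\phi(\lambda z)-\phi(z)$ has no zero on a small punctured disc.

So locally $\Phi=\psi\circ\zeta$, with $\psi$ a branch and $\zeta$ a nonconstant holomorphic function. By $(*)$, the germ $\pi(x)=[\psi,\zeta(x)]$ does not depend on this factorisation. We obtain an open holomorphic map $\pi:Z\to\mathcal S$ with $\pi\circ g=A_g\circ\pi$.

**Step 3: uniformisation.** The image $\Sigma=\pi(Z)$ is a connected Riemann surface. Each $u_h$ descends to a bounded nonconstant harmonic function on it. The universal cover of $\Sigma$ is therefore the disc $\mathbb D$. Lift $\pi$ to $\tilde\pi:Z\to\mathbb D$.

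For each $g\in G$, some lift $\rho(g)\in\mathrm{Aut}(\mathbb D)$ of $A_g|_\Sigma$ satisfies $\tilde\pi\circ g=\rho(g)\circ\tilde\pi$. This equation determines $\rho(g)$, because $\tilde\pi$ is open. Hence $\rho:G\to\mathrm{Aut}(\mathbb D)\cong\mathrm{PSL}_2(\mathbb R)$ is a homomorphism.

Choose $x\in Z$ satisfying Lemma 3.4(d). If $g\in\ker\rho$, then $g\cdot u(x)=u(gx)=u(x)$. Therefore
$$|\mathbf 1_{go}-\mathbf 1_o|\le2\,|u(x)-\mathbf 1_o| .$$
By (3), $\ker\rho$ has bounded orbits. ∎

## 4. Proof of Theorem D

Finite covers of $X$ are again smooth quasi-projective surfaces, so we may pass to finite-index subgroups freely. Note that $\mathbb R$, and hence $\mathbb Z$, embeds in $\mathrm{PSL}_2(\mathbb R)$.

### Cube complexes

We use induction on $\dim Y$. There is nothing to prove if orbits are bounded.

Suppose $G$ has no finite orbit in $Y\cup\partial Y$, and apply (T4). The action of the finite-index subgroup on each irreducible factor is essential. It has no finite orbit at infinity, because the boundary of a factor embeds equivariantly in $\partial Y$. Apply Proposition 3 to each factor and take the product of the resulting homomorphisms.

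In the remaining case, we may assume $G$ fixes a point of $\partial Y$, represented by a CAT(0) geodesic ray $c$. We use a standard reduction (compare [CFI]). Partition the hyperplanes into two invariant sets: $W'$ consists of those from which $c$ stays at bounded distance, and $W''$ consists of the rest. Let $Y'$ and $Y''$ be the corresponding restriction quotients [CS, §2.3], the cube complexes dual to these families. The combinatorial distance in $Y$ is the sum of the distances in $Y'$ and $Y''$. So it suffices to treat these two actions.

The distance from $c(s)$ to a hyperplane is convex in $s$. For a hyperplane in $W''$ it therefore tends to infinity. Choose the side that eventually contains $c$. These choices are $G$-invariant and pairwise intersecting. By (T6), a finite-index subgroup maps to some $\mathbb Z^r$ with kernel locally elliptic on $Y''$.

It remains to show that $\dim Y'<\dim Y$. The ray $c$ crosses infinitely many hyperplanes, and by convexity they all lie in $W''$. Fix $\hat h\in W'$. A hyperplane crossed by $c$ and not transverse to $\hat h$ separates $\hat h$ either from $c(0)$ or from a tail of $c$. There are only finitely many of each kind, since $c$ stays at bounded distance from $\hat h$. So every pairwise transverse family in $W'$ can be enlarged by a hyperplane of $W''$. Thus $\dim Y'<\dim Y$, and induction applies.

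### Proper quasi-trees

Let $G$ act on a proper quasi-tree $Q$. If there are no loxodromic elements, (T2) applies. If a subgroup of index at most two fixes a boundary point, (T1) gives a homomorphism from it to $\mathbb R$. The kernel is locally elliptic by (T2).

Otherwise, by Gromov's classification of actions, $G$ contains two independent loxodromics. We reduce to a tree, as [B2] does for locally finite orbits. Let $q:Q\to T$ be a quasi-isometry to a simplicial tree, and let $O\subset Q$ be an orbit. Since $G$ is finitely generated, $O$ is coarsely connected. So $q(O)$ is at finite Hausdorff distance from its convex hull $T_1$. Let $T_2$ be the subtree formed by all bi-infinite geodesics of $T_1$.

There are three quasi-geodesic rays in $O$ with a common origin and distinct endpoints. Translating them by $G$ shows that every point of $q(O)$ is uniformly close to the centre of an infinite tripod in $T_1$. Hence $T_2$ is bushy and quasi-isometric to $O$.

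The tree $T_2$ has no leaves. A vertex of valence at least $k$ therefore gives $k$ points at distance $L$ from it that are pairwise $2L$ apart. For a fixed large $L$, these yield $k$ points of $O$ that are 1-separated and lie in a ball of fixed radius centred on $O$. Since $Q$ is proper and $G$ is transitive on $O$, the number $k$ is uniformly bounded.

By (T3), the action on $O$ is quasi-conjugate to an action on a bushy simplicial tree. The same subgroups have bounded orbits in both actions, so the cube complex case finishes the proof. ∎

## 5. Proofs of Theorem A and Corollary B

Let $\Gamma=\mathrm{PMod}(S_{0,5})$. It is the fundamental group of the smooth quasi-projective surface
$$\{(x,y)\in(\mathbb C\setminus\{0,1\})^2:x\ne y\}.$$
We use the following standard facts [FM, Chapters 4, 8, 9].

- The point-pushing subgroup $F_3$ is normal in $\Gamma$, and conjugation embeds $\Gamma$ in $\mathrm{Aut}(F_3)$. In particular, $\Gamma$ has trivial centre.
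- The pure braid group $P_4$ is isomorphic to $\Gamma\times\mathbb Z$.
- The subgroup $P_3\cong F_2\times\mathbb Z$ of $P_4$ meets the centre of $P_4$ trivially, so it embeds in $\Gamma$.

**Lemma 5.1.** Every group in (1) contains $\Gamma$.

*Proof.* For $n\ge4$ we have $\Gamma\le P_4\le B_n$. By [DFG], $B_4/Z(B_4)$ is a subgroup of index two in $\mathrm{Aut}(F_2)$. So $\Gamma$ has finite index in $\mathrm{Aut}(F_2)$. The group $\mathrm{Aut}(F_2)$ embeds in $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for $n\ge3$.

Suppose $3g-3+p\ge2$. Choose a subsurface $S'\subset S_{g,p}$ with no unpunctured complementary disc, as follows. If $g=0$, take a disc with four punctures. If $g\ge1$, take a torus with two boundary components. In both cases $\mathrm{Mod}(S')$ contains $B_4$, using the Birman–Hilden theorem in the second case [FM, §9.4]. The kernel of $\mathrm{Mod}(S')\to\mathrm{Mod}(S_{g,p})$ consists of products of boundary twists [FM, Theorem 3.18]. It is central, so it meets $\Gamma$ trivially. ∎

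*Proof of Theorem A.* Apply Theorem D to the actions of $\Gamma\cap G_0$ on the spaces $Y_i$. We obtain a finite-index subgroup $\Lambda\le\Gamma\cap G_0$ and homomorphisms $\rho_1,\dots,\rho_r:\Lambda\to\mathrm{PSL}_2(\mathbb R)$ whose common kernel is locally elliptic on every $Y_i$.

The group $\Lambda$ contains a copy of $F_2\times\mathbb Z$. Centralisers of nontrivial elements of $\mathrm{PSL}_2(\mathbb R)$ are abelian, so each $\ker\rho_j$ is nontrivial.

Put $N=\Lambda\cap F_3$, a nonabelian free normal subgroup of $\Lambda$. An automorphism of $F_3$ fixing a finite-index subgroup pointwise is trivial, by uniqueness of roots. So $N$ has trivial centraliser in $\Lambda$. Normal subgroups with trivial intersection commute, and hence $N\cap\ker\rho_j\ne1$ for each $j$.

In a nonabelian free group, a finite intersection of nontrivial normal subgroups is nontrivial, and is itself nonabelian free. Thus $N\cap\bigcap_j\ker\rho_j$ contains a free subgroup of rank two. This subgroup has bounded orbits on every $Y_i$. ∎

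*Proof of Corollary B.* Suppose $G$ is in the list (1). Theorem A rules out (b). It also rules out (c): a finitely generated subgroup of a right-angled Artin group acts properly on the universal cover of a finite Salvetti complex.

Suppose (a) holds. Pass to a finite-index subgroup acting factorwise, with the line factors grouped into a Euclidean factor $\mathbb R^k$. Theorem A gives a subgroup $F_2$ with bounded orbits on all the other factors. This subgroup acts properly on $\mathbb R^k$, so it is virtually abelian by Bieberbach's theorem. This is a contradiction.

The groups outside (1) are virtually free, except for $B_3$, which is virtually $F_2\times\mathbb Z$. They satisfy (c). Inducing the obvious action from a finite-index subgroup gives a proper action on a finite product of locally finite trees. So they also satisfy (a) and (b). ∎

## 6. Proof of Theorem C

### Part 1

Let $S'$ be a component of genus at least two of the surface cut along $c$. Then $T_c$ is the image of a boundary twist $z$, which is central in $P=\mathrm{PMod}(S')$. The group $P$ has finite abelianisation [FM, §5.1].

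If the assertion fails, some normal subgroup $H\le P$ of finite index $d$ acts with $z^d$ loxodromic. There is then a homomorphism $\beta:H\to\mathbb R$ with $\beta(z^d)\ne0$. In the hyperbolic case, $H$ fixes the attracting point of $z^d$ and (T1) applies. In the Euclidean case, the linear parts of $H$ fix the vector $v\ne0$ by which $z^d$ translates its axes, and we take $\beta(h)=\langle h(0),v\rangle$.

The transfer homomorphism $P\to H^{\mathrm{ab}}$ sends the central element $z$ to $z^d$. Composing it with $\beta$ gives a nonzero homomorphism $P\to\mathbb R$, a contradiction. ∎

### Part 2

Gersten's group is
$$K=\langle a,b,c,\phi\mid \phi a\phi^{-1}=a,\ \ \phi b\phi^{-1}=ba,\ \ \phi c\phi^{-1}=ca^2\rangle .$$
It embeds in $\mathrm{Aut}(F_3)$, with $a,b,c$ acting as inner automorphisms [Ge]. Hence it embeds in $G$. The elements $\phi$, $a\phi=b^{-1}\phi b$ and $a^2\phi=c^{-1}\phi c$ are conjugate in $K$.

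Given an action as in the statement, restrict it to a normal subgroup $H\le K$ of finite index $d$. Define
$$Q(g)=\sum_{kH\in K/H}\tau(kg^dk^{-1})^2\qquad(g\in K).$$
This function is well defined and invariant under conjugation in $K$.

On a finitely generated abelian subgroup of $H$, the function $\tau$ is the norm of a homomorphism to a Euclidean vector space. In the hyperbolic case, either $\tau$ vanishes on the subgroup, or the subgroup fixes an endpoint of a loxodromic and (T1) applies. In the Euclidean case, the subgroup acts by translations on an invariant affine subspace.

So $Q$ satisfies the parallelogram law on $\langle a,\phi\rangle\cong\mathbb Z^2$:
$$Q(a^2\phi)+Q(\phi)=2Q(a\phi)+2Q(a).$$
The three conjugate elements have the same value of $Q$, so $Q(a)=0$. Hence $\tau(a^d)=0$, and $a$ is the required element. ∎

On a quasi-tree or a Euclidean space, an isometry that is not loxodromic has bounded orbits. So $\langle a\rangle$ has bounded orbits on any finite product of such spaces on which a finite-index subgroup acts factorwise. This answers Button's Question 1.

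### Part 3

Let $L:B_n\to\mathrm{GL}_N(\mathbb Z[q^{\pm1},t^{\pm1}])$ be the Lawrence–Krammer representation. We use two results.

- [Kr, Theorem 6.1] If $k$ and $l$ are the least and greatest exponents of $t$ in $L(g)$, then $\max(l-k,l,-k)$ is the word length of $g$ with respect to the finite generating set of simple braids.
- [Bu] The representation preserves a sesquilinear form that is definite for $(q,t)$ in a nonempty open subset of the torus $|q|=|t|=1$.

First, if $g\ne1$, the characteristic polynomial of $L(g)$ depends on $t$. Otherwise, by the Cayley–Hamilton theorem, all positive powers of $L(g)$ would be $\mathbb Z[q^{\pm1}]$-linear combinations of $I,L(g),\dots,L(g)^{N-1}$. Their exponents of $t$ would be bounded, and so would the word lengths of the powers of $g$. This is impossible because $B_n$ is torsion-free.

Choose algebraically independent $(q_0,t_0)$ in the open set above. Specialise $L$ at $(q_0,t_0e^{is})$ and conjugate by the square root of the positive definite Gram matrix. This gives a smooth family of representations $L_s:B_n\to U(N)$ for small real $s$. Let $\dot L$ be its derivative at $s=0$. Then
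$$g\cdot\xi=L_0(g)\,\xi\,L_0(g)^{-1}+\dot L(g)L_0(g)^{-1}$$
defines an isometric action on the Euclidean space $\mathfrak u(N)$.

If $g$ fixes $\xi$, then $\dot L(g)=[\xi,L_0(g)]$. So the characteristic polynomial of $L_s(g)$ has zero derivative at $s=0$. The $t$-derivatives of its coefficients are therefore integer Laurent polynomials vanishing at $(q_0,t_0)$. By algebraic independence they vanish identically, so $g=1$. The action is free. ∎

### Membership in $\mathcal M$

A Euclidean isometry without fixed points is loxodromic, and Euclidean space is a product of simplicial lines. Part 3 therefore gives $B_n\in\mathcal M$.

The groups $\mathrm{Mod}(S_{0,p})$ and $\mathrm{Aut}(F_2)$ virtually embed in braid groups, so they lie in $\mathcal M$. The group $\mathrm{Mod}(S_{2,0})$ maps to $\mathrm{Mod}(S_{0,6})$ with finite kernel [FM, §9.4]. Pulling back a purely loxodromic action shows that it also lies in $\mathcal M$. The smaller cases in the statement are virtually free.

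Conversely, Parts 1 and 2 exclude $\mathrm{Mod}(S_{g,0})$ for $g\ge3$ and $\mathrm{Aut}(F_n)$ for $n\ge3$. Indeed, an element acting factorwise is loxodromic on a product only if it is loxodromic on some factor. ∎
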